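\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,euscript}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F_2}
\newcommand{\HH}{\mathbb H}
\newcommand{\sA}{\EuScript A}
\newcommand{\sF}{\EuScript F}
\newcommand{\sO}{\EuScript O}
\newcommand{\sV}{\EuScript V}
\newcommand{\CS}{\mathcal S}
\newcommand{\w}{\mathfrak w}
\newcommand{\bp}{\mathbf p}
\newcommand{\bz}{\mathbf z}
\newcommand{\hR}{\widehat R}
\newcommand{\ps}{\partial_s}
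\newcommand{\pt}{\partial_t}
\newcommand{\Step}[1]{\medskip\noindent\textit{Step #1.}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\HF}{HF}

\title{The Algebra of the Infrared Computes the Fukaya-Seidel Category}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gaiotto, Moore and Witten attach to a Landau-Ginzburg model an $A_\infty$-category built only from gradient lines and from solutions of the complex gradient flow equation on the plane. They predicted, and Kapranov-Kontsevich-Soibelman conjectured, that it is the Fukaya-Seidel category. We prove this over $\F$, for generic K\"ahler metrics and critical values in general position, in a class of exact models containing the standard polynomial and Laurent polynomial examples.

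The equivalence is an explicit functor, which counts solutions on a half plane with boundary on Lefschetz thimbles. It is compatible with removing critical values one at a time. This reduces the problem to a single segment, where the solutions of least energy can be written down.
\end{abstract}

\maketitle
\tableofcontents

\part{Introduction}

\section{Introduction}

\subsection{Motivation: a Morse complex for holomorphic functions}
Let $W=L+iH$ be a holomorphic Morse function on a K\"ahler manifold $M$, with critical points $x_k$ and critical values $w_k$. Its basic symplectic invariant is the Fukaya-Seidel category, which counts holomorphic polygons with boundary on Lefschetz thimbles \cite{S08}. A program going back to Donaldson-Thomas \cite{DT} asks for a description closer to Morse theory. Its only ingredients should be critical points, gradient lines, and solutions of the \emph{complex gradient flow equation}
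\begin{equation}\label{E.main}
P:\R^2\to M,\qquad \ps P-J\pt P=\nabla L(P).
\end{equation}
No Lagrangian submanifold would enter, so such a description would make formal sense for the holomorphic functionals of gauge theory.

There are two candidates. In the proposal of Haydys \cite{Hay}, which Wang \cite{Wang} turned into a rigorous construction, the phase of $W$ rotates over the domain. Gaiotto-Moore-Witten \cite{GMW1,GMW2} keep \eqref{E.main} as it stands. A gradient line of $\re(e^{-i\theta}W)$ between two critical points, called a \emph{soliton}, lies over a straight segment in $\C$. A convex polygon of solitons is an asymptotic condition for \eqref{E.main}, and the solutions are known as \emph{$\zeta$-instantons} or domain wall junctions. Gaiotto-Moore-Witten predicted that instantons degenerate along plane graphs called \emph{webs}, so that the counts of rigid instantons satisfy a Maurer-Cartan equation. These counts then define an $A_\infty$-category $\sV$, whose morphisms are convex chains of solitons. Their main prediction is that $\sV$ is the Fukaya-Seidel category.

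Kapranov-Kontsevich-Soibelman rewrote this ``algebra of the infrared'' in terms of secondary polytopes and stated the prediction as \cite[Conjecture 14.10]{KKS}. Wang points out that his paper does not implement it \cite[Section 1.5]{Wang}, and the recent accounts \cite{KS,Li} still describe it as a conjecture.

\subsection{Main results: webs versus thimbles}
We work over $\F$. Let $\sA$ be Seidel's directed $A_\infty$-category of the thimbles over the rays $w_k+\R_+$. The hypotheses below are explained in Definitions \ref{D.tame}, \ref{D.general} and \ref{D.regular}.

\begin{theorem}[The main result]\label{T.main}
Let $(M,W)$ be an affine tame Landau-Ginzburg model with $\dim_\C M\ge2$, whose critical values are in general position. An arbitrarily small, compactly supported change of the K\"ahler potential makes it regular. For every regular model the following holds.
\begin{enumerate}[label=$(\arabic*)$]
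\item There are finitely many rigid instantons up to translation, and their counts satisfy the Maurer-Cartan equation. Hence the web category $\sV$ is defined.
\item Counting solutions on the half plane with boundary on thimbles defines an $A_\infty$-functor
\[
F:\sA\longrightarrow\sV,
\]
and $F$ is a quasi-isomorphism.
\end{enumerate}
If $2c_1(TM)=0$, then both categories are $\Z$-graded and $F$ respects the gradings.
\end{theorem}

Thus the twisted complexes over $\sV$, which are the branes of \cite{GMW1}, form the derived Fukaya-Seidel category. All its operations are determined by finitely many counts of solutions to the unperturbed, translation invariant equation \eqref{E.main}. In the other direction, Floer theory now produces solutions of \eqref{E.main}.

\begin{corollary}\label{C.triangle}
Suppose moreover that there are three critical values, with $\im w_1<\im w_2<\im w_3$ and with $w_2$ to the left of $[w_1,w_3]$. Then the count of instantons asymptotic to the triangle $w_1w_2w_3$ induces the Floer product of the three thimbles. In particular such instantons exist whenever this product is non-zero.
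\end{corollary}

For instance, this applies to a suitable rotation of the mirror $x+y+1/xy$ of $\C\mathbb P^2$, whose product was computed in \cite{S01}.

\begin{remark}
The conjecture of \cite{KKS} is posed in characteristic zero. We do not treat orientations, and so, like \cite{Wang}, we obtain a statement in characteristic two. Non-exact and infinite dimensional models are not considered either.
\end{remark}

\subsection{The idea of Theorem \ref{T.main}}
For any solution of \eqref{E.main}, the map $W\circ P$ is the gradient of a subharmonic function $u$. Seen from far away, $u$ is convex and piecewise linear, and its corner locus is a web. This gives compactness, both on the plane and on the half plane. On the half plane, the ends of the one-dimensional moduli spaces are exactly the terms of the equation for an $A_\infty$-functor.

The main point is to show that this functor is an equivalence. Fix two critical values $w_i,w_j$. Deleting an extreme critical value to the right of $[w_i,w_j]$ is a quotient operation on both $\sA$ and $\sV$, and $F$ descends to the quotients. When no such value is left, the morphisms in $\sV$ are spanned by the solitons over $[w_i,w_j]$. In $\sA$, Seidel's mutation theorem lets us replace the two thimbles by thimbles running along this segment. The solitons themselves then solve the half plane problem with zero energy, so $F$ is triangular with ones on the diagonal.

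\subsection{Relation with earlier work}
Webs, the category $\sV$ and the expected ends of the moduli spaces are due to Gaiotto-Moore-Witten. They also argue on physical grounds that half plane instantons should relate $\sV$ to the Fukaya-Seidel category. The identity behind the function $u$ underlies the integral BPS equations of \cite{CHT} and the absence of point-like instantons in \cite{GMW1,Wang}. Convexity of subharmonic functions with finitely many gradients is studied in \cite{BB}. The link between convex paths and iterated Picard-Lefschetz formulae is due to Kapranov-Soibelman-Soukhanov \cite{KSS}. Our growth conditions and $C^0$-estimate are modeled on \cite{FJR,FJY,Wang}, and our treatment of injective points on \cite{FHS}. Comparing two categories through an energy filtration is the strategy of \cite{Wang}.

From Floer theory we use the standard analysis of holomorphic polygons \cite[Sections 8--9]{S08} and one structural result, Theorem \ref{T.Seidel}.

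\subsection{Outline of the paper}
Section \ref{S.webs} defines the two categories. Section \ref{S.moduli} sets up the moduli spaces and proves the $C^0$-estimate and transversality. Section \ref{S.compact} proves convergence to webs. Section \ref{S.glue} proves the gluing theorem and constructs $F$. Section \ref{S.proof} shows that $F$ is a quasi-isomorphism.

\part{Instantons}

\section{Webs and Thimbles}\label{S.webs}

\subsection{Affine tame Landau-Ginzburg models}
Write $L_\theta+iH_\theta=e^{-i\theta}W$, so that $\nabla H_\theta=J\nabla L_\theta$. The Hamiltonian vector field of a function $K$ is $X_K=J\nabla K$. The letters $C,c$ denote positive constants which may change from line to line.

\begin{definition}\label{D.tame}
Let $W$ be a holomorphic Morse function on a connected complete K\"ahler manifold $M$, and let $r$ be the distance from a base point. We call $(M,W)$ \emph{affine tame} if
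\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} $\omega=d\lambda$, where $\lambda=-d\psi\circ J$ for an exhausting function $\psi$;
\item\label{A2} $r+|\lambda|\le C(1+|\nabla L|)$ and $|W|\le C(1+|\nabla L|^2)$;
\item\label{A3} there is a proper holomorphic map $f:M\to\C^N$ with $|dW|+|df|\le Ce^{Cr}$;
\item\label{A4} over each bounded subset of $\C$, the fiberwise critical points of $\psi$ form a bounded set.
\end{enumerate}
\end{definition}

\begin{example}
A Morse polynomial on flat $\C^n$ with $|\nabla L|\ge c|x|$ near infinity is affine tame. Indeed, the curve selection lemma gives $|W|\le C(1+|x||\nabla L|)$, and shows that $W$ is unbounded along any semialgebraic curve to infinity on which $\nabla L\in\C x$.

A convenient non-degenerate Morse Laurent polynomial on flat $(\C^*)^n$ is also affine tame. Put $\nu=(\log|x_b|)_b$, and let $e^h$ be the largest absolute value of a monomial of $W$. Near infinity, $h\ge c|\nu|$ and $|\nabla L|\ge ce^h$. If $W$ is bounded, then $\sum\nu_bx_b\partial_bW=O(e^h)=o(|\nu||\nabla L|)$, which gives \ref{A4}.
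\end{example}

By \ref{A2} there are finitely many critical points $x_1,\dots,x_m$, also called \emph{vacua}. We assume that $\im w_1<\dots<\im w_m$.

\subsection{Solitons, webs and fans}
Points of the domain are written $z=s+it$, and $z\cdot w$ is the Euclidean product. The complex structure and the orientation of the domain are those of the coordinate $t+is$. Let $\HH=\{s\ge0\}$.

For $k\ne l$ put $\theta=\arg(w_l-w_k)$, $\sigma=z\cdot e^{i\theta}$ and $\tau=z\cdot ie^{i\theta}$. In these coordinates \eqref{E.main} reads
\begin{equation}\label{E.rot}
\partial_\tau P+J\partial_\sigma P-\nabla H_\theta=0.
\end{equation}
A \emph{$kl$-soliton} is a flow line $p$ of $\nabla L_\theta$ from $x_k$ to $x_l$, normalized by $W(p(0))=(w_k+w_l)/2$. Reversal identifies $kl$-solitons with $lk$-solitons. Each soliton gives solutions $p(\sigma-a)$ of \eqref{E.main}, and we call $a$ the \emph{offset}.

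A \emph{tropical function} is a function $U(z)=\max_k(w_k\cdot z+c_k)$ with $c_k\in\R\cup\{-\infty\}$. Its corner locus is a graph whose faces are labeled by vacua. The \emph{wall} between the faces $k$ and $l$ is orthogonal to $w_l-w_k$. A \emph{plane web} is such a graph with at least one vertex, where we allow additional bivalent vertices on the walls. A \emph{half plane web} is the analogous graph in $\HH$, together with a non-empty finite set of \emph{boundary vertices}. This set contains all points where a wall meets $\partial\HH$, and it may contain points of valence zero. Bounded edges are called \emph{internal}, and the others \emph{legs}.

Fix a combinatorial type $\w$ of webs. The positions $\bz=(z^\alpha)$ of its vertices satisfy one linear equation for each internal edge:
\[
(A\bz)_e:=(z^\alpha-z^{\alpha'})\cdot(w_l-w_k)=0,
\]
where $e$ joins $\alpha,\alpha'$ and separates the faces $k,l$. The webs of type $\w$ form an open convex cone in $\ker A$, whose dimension we denote by $\dim\w$. A type with more than one vertex has $\dim\w\ge3$ in the plane and $\dim\w\ge2$ in $\HH$, because of translations and scaling. It is \emph{taut} if equality holds.

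\begin{definition}\label{D.general}
The critical values are in \emph{general position} if their imaginary parts are distinct, no three are collinear, and $A$ is surjective for every type of plane or half plane web.
\end{definition}

This is the standing assumption of \cite{GMW2} that there are no exceptional webs; see also \cite[Section 5.2]{KSS}. It holds for generic configurations of points by Whiteley's theorem on liftings of plane pictures \cite{Wh}. We assume it from now on.

Read counterclockwise, the labels around an interior vertex form a convex polygon, possibly a bigon. The labels around a boundary vertex form a \emph{convex path}. This is a sequence $k_0<\dots<k_q$, $q\ge0$, for which the angles $\arg(w_{k_a}-w_{k_{a-1}})\in(0,\pi)$ increase; so a convex path bulges to the right. Its \emph{region} is $\conv\{w_{k_a}\}+\R_-$. The legs of a web determine a polygon or a path in the same way. By Legendre duality, this polygon or region is tiled by the polygons and regions of the vertices.

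A \emph{fan} is a convex polygon or convex path with a soliton chosen for each side. A \emph{decoration} of a web is a choice of soliton for each edge. It determines a fan at each vertex and a fan of legs.

\subsection{The web category}
Suppose that there are finitely many solitons, and that a number $\beta(\bp)\in\F$ is given for each polygonal fan $\bp$. The \emph{weight} of a decorated web is the product of the values of $\beta$ at its interior vertices. The \emph{Maurer-Cartan equation} says that, for every polygonal fan $\bp$,
\begin{equation}\label{E.MC}
\text{the weights of the decorated taut plane types with legs $\bp$ add up to zero.}
\end{equation}

Let $\hR_{ij}$ be the vector space with basis the fans on convex paths from $i$ to $j$. Thus $\hR_{ii}=\F$, and $\hR_{ij}=0$ for $i>j$. Let $R_{ij}\subset\hR_{ij}$ be spanned by single solitons. Define
\begin{equation}\label{E.mu}
\mu^d(\bp_d,\dots,\bp_1)=\sum_\w\operatorname{weight}(\w)\cdot(\text{the fan of legs of }\w).
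\end{equation}
The sum is over decorated taut half plane types whose boundary vertices carry the fans $\bp_1,\dots,\bp_d$, in order of increasing $t$.

\begin{lemma}[\cite{GMW1,KKS}]\label{L.Ainfty}
If \eqref{E.MC} holds, then \eqref{E.mu} defines a strictly unital $A_\infty$-category $\sV$ with objects $1,\dots,m$ and $\hom(i,j)=\hR_{ij}$.
\end{lemma}

\begin{proof}
We recall the argument. Modulo translation and scaling, the half plane webs of a three-dimensional type form an interval. Since all the maps $A$ are onto, each end of it is a taut web with another taut web inserted at one vertex, and each such insertion occurs as an end. Insertions at interior vertices cancel by \eqref{E.MC}. Insertions at boundary vertices are the terms of the $A_\infty$-relation. Finally, a boundary vertex of valence zero moves freely, so a taut web containing one has exactly one other vertex. This is strict unitality.
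\end{proof}

\subsection{The Fukaya-Seidel category}
A \emph{vanishing arc} is an embedded path which starts at a critical value, is straight near it, avoids the other critical values, and ends as a horizontal ray pointing right. By \ref{A2}, parallel transport is complete, so the arc has a Lefschetz thimble $\Lambda$. An \emph{ordered collection} is a finite list of thimbles whose arcs have strictly decreasing heights at infinity. With compactly supported Floer and perturbation data \cite[Sections 8--9]{S08}, it defines a directed $A_\infty$-category $\sO$. The polygons involved stay in a compact set, by the maximum principle for $W$ and $\psi$.

Let $\gamma_k$ run horizontally from $w_k$ to the right, beyond all critical values, and then descend and end below $\gamma_1,\dots,\gamma_{k-1}$. Its thimble is $\Lambda_k$. We define $\sA$ as the directed category of $(\Lambda_1,\dots,\Lambda_m)$.

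By \ref{A4}, a large compact piece $\{|W|\le R,\ \psi\le R'\}$ is a Lefschetz fibration with Stein fibers. The usual modification near its horizontal boundary puts it in Seidel's form, without changing the thimbles or the polygons. The Fukaya-Seidel category $\sF$ of $(M,W)$ is the derived Fukaya category of this fibration. We use the following known properties.

\begin{theorem}[Seidel]\label{T.Seidel}
Thimbles are objects of $\sF$, and isotopic arcs give isomorphic objects.
\begin{enumerate}[label=$(\alph*)$]
\item For an ordered collection there is an $A_\infty$-functor $\sO\to\sF$, which is a quasi-isomorphism on $\hom(\Lambda,\Lambda')$ whenever $\Lambda$ precedes $\Lambda'$.
\item The thimbles of $m$ disjoint arcs, listed by increasing height at infinity, form a full exceptional collection. Hurwitz moves act by mutations. That is, if $\Lambda'$ is obtained by sliding the arc of $\Lambda$ up across the next arc, whose thimble is $\Lambda''$, then there is an exact triangle
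\[
\Lambda'\to\Lambda\to\Hom(\Lambda,\Lambda'')^\vee\otimes\Lambda''.
\]
\end{enumerate}
\end{theorem}

See \cite{S03} and \cite[Section 18]{S08}. The latter excludes characteristic two. Generation by thimbles with arbitrary coefficients is proved in \cite{GPS}, and the statement on mutations follows formally from it, by applying it to both bases.

\section{Moduli Spaces}\label{S.moduli}

\subsection{Instantons on the plane and the half plane}
A \emph{model map} for a fan $\bp$ is defined for large $|z|$ as follows. On disjoint conical neighborhoods of the legs it equals the solitons of $\bp$, with some offsets. In the sectors between them it is cut off to the vacua. Fix a small $\delta>0$, less than all the decay rates that appear below. A \emph{plane instanton} with fan $\bp$ is a solution of \eqref{E.main} whose difference from a model map lies in $e^{-\delta|z|}L^4_1$.

Now take thimbles $\Lambda^0,\dots,\Lambda^d$, $d\ge1$, in order from an ordered collection, and marked points $t_1<\dots<t_d$ on $\partial\HH$. Assume that $\Lambda^0$ and $\Lambda^d$ start at $x_i$ and $x_j$, in directions other than $\pi$. A \emph{half plane instanton} consists of the marked points and a solution of
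\begin{equation}\label{E.half}
(dP-\nabla L\otimes ds-X_K-Y)^{0,1}=0
\end{equation}
on the punctured half plane. It maps the $a$-th boundary component to $\Lambda^a$. At $t_a$ it converges to a generator $y_a$ of $\hom(\Lambda^{a-1},\Lambda^a)$. At infinity it has a fan on a convex path from $i$ to $j$.

In \eqref{E.half}, the $(0,1)$-part is taken with respect to a family $J_z$. The pair $(K,J_z)$ is a perturbation datum in the sense of \cite{S08}, converging exponentially to the Floer data on the strip-like ends. The term $Y$ is a bounded $1$-form with values in vector fields, needed only in Lemma \ref{L.segment}. We require $K=Y=0$ and $J_z=J$, except over a fixed compact set $M_0\subset M$ and within distance $1$ of the marked points. In strip-like coordinates $\nabla L\otimes ds$ and $Y$ decay exponentially. So near the marked points the usual analysis applies, and the bubbles there are the polygons defining $\sO$.

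The configurations of marked points modulo translation form an open cell. Compactify it by letting points collide and by letting gaps become infinite. We choose data which depend smoothly on this compact parameter, and which restrict on each boundary stratum to the data of the pieces. They are constructed by induction on $d$ as in \cite[Section 9]{S08}, and the induction extends any choices already made on subcollections.

\subsection{Linear analysis}
A $kl$-soliton $p$ has the self-adjoint operator $A_p=J\partial_\sigma-\Hess H_\theta$. Its essential spectrum has a gap around zero \cite[Section 3.2]{Wang}. We call $p$ \emph{non-degenerate} if $\ker A_p=\R\dot p$. Equivalently, the two vanishing cycles over the midpoint of $[w_k,w_l]$ meet transversally at $p(0)$.

\begin{lemma}[Model operators]\label{L.model}
Consider the linearization of \eqref{E.main} as an operator $L^4_1\to L^4$.
\begin{enumerate}[label=$(\alph*)$]
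\item At a vacuum $x_k$ it is invertible on the plane. It is also invertible on $\HH$ with boundary condition $T_{x_k}\Lambda$, if $\Lambda$ starts at $x_k$ in a direction other than $\pi$.
\item At a non-degenerate soliton it is invertible after conjugation by $e^{\pm\delta\tau}$. Its kernel in $e^{\delta|\tau|}L^4_1$ is $\R\dot p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Up to a unitary factor, each operator is $\pt+A$ or $\partial_\tau+A_p$, with a self-adjoint second term whose essential spectrum misses zero. In $(a)$, an element of $\ker A$ is a decaying solution of $\ps\xi=(\Hess L)\xi$. On the line there is none. On the half line, its initial value lies in $T_{x_k}\Lambda\cap JE_+$, where $E_+$ is the positive eigenspace of $\Hess L$. A thimble in the direction $\theta$ has tangent space $e^{J\theta/2}E_+$, so this intersection is zero. In $(b)$, zero is an isolated simple eigenvalue.
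\end{proof}

The operators in $(a)$ stay invertible after conjugation by slowly varying weights. Hence there is $\epsilon_0>0$ with the following property. If a solution is $\epsilon_0$-close to $x_k$ on a disc or half disc of radius $R$ about $z$, with boundary condition as in $(a)$, then
\begin{equation}\label{E.decay}
\dist(P(z),x_k)\le Ce^{-cR},
\end{equation}
and likewise for all derivatives.

Suppose that all solitons are non-degenerate. The linearization $D_P$ at an instanton acts on $e^{-\delta|z|}L^4_1$, enlarged by one dimension for each offset and each marked point. On strip-like ends we use the usual norms. Patching the inverses from Lemma \ref{L.model} shows that $D_P$ is Fredholm. We write $\ind P$ for its index and call $P$ \emph{regular} if $D_P$ is onto.

\begin{definition}\label{D.regular}
The model $(M,W)$ is \emph{regular} if all solitons are non-degenerate and all plane instantons are regular.
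\end{definition}

Half plane instantons are regular for generic $(K,J_z)$, by the usual argument for domain dependent data. Translations act freely on all instantons other than solitons. So these have index at least $2$ on the plane, and at least $1$ on $\HH$. We call them \emph{rigid} when equality holds.

\subsection{The $C^0$-estimate}

\begin{proposition}\label{P.C0}
All plane instantons take values in one compact subset of $M$, which can be kept fixed under small changes of the potential. The same is true of half plane instantons with given thimbles and data. In both cases the energy on unit discs is uniformly bounded, and so are all derivatives away from the marked points.
\end{proposition}

\begin{proof}
We treat $\HH$; on the plane the boundary terms are absent. Put $e=|dP-X_K|$ and $\chi=e^{-\epsilon|z-z_0|}$, with $\epsilon$ small. Let $B$ be the union of the unit half discs about the marked points. The norms of $K$ and $X_K$ are at most $C/\dist(z,\{t_a\})$, so they have bounded integral over $B$. The curvature of $K$ also has bounded integral.

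\Step1 Applying $dW$ to the equation gives
\[
\ps(L\circ P)+\pt(H\circ P)=|\nabla L|^2+O\big(1_B(1+e+|X_K|)\big).
\]
Multiply by $\chi$ and integrate by parts:
\[
\int\chi|\nabla L|^2+\int_{\partial\HH}\chi L\le\epsilon\int\chi|W|+C+C\Big(\int\chi e^2\Big)^{1/2}.
\]
On the thimbles $L\ge|W|-C$. By \ref{A2}, the first term on the right is absorbed on the left. Thus
\begin{equation}\label{E.est1}
\int\chi|\nabla L|^2+\int_{\partial\HH}\chi|W|\le C+C\Big(\int\chi e^2\Big)^{1/2}.
\end{equation}

\Step2 Let $h$ be a primitive of $\lambda$ on a thimble. Over the horizontal part of the arc, parallel transport has velocity $\nabla L/|\nabla L|^2$, on which $\lambda$ is bounded by \ref{A2}. Hence $|h|\le C(1+|W|)$.

Up to curvature, $\frac12e^2$ is the sum of $|(dP-X_K)^{0,1}|^2$ and the density of $d(P^*\lambda-K(P))$. The first term is at most $C(1+|\nabla L|^2)$. Integrate the second by parts against $\chi$, and then once more along the boundary, where $P^*\lambda=d(h\circ P)$. The marked points contribute bounded terms. Using \ref{A2} we obtain
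\[
\int\chi e^2\le C+C\int\chi|\nabla L|^2+C\int_{\partial\HH}\chi|W|.
\]
Together with \eqref{E.est1}, this bounds all three integrals, independently of $P$ and $z_0$.

\Step3 Choose $r_0$ with $M_0\subset\{r\le r_0\}$. By Step 2 and \ref{A2}, $(r\circ P-r_0)_+$ is bounded in $L^2_1$ on every half disc of fixed radius. By Trudinger's inequality, $e^{Cr\circ P}$ is bounded in $L^4$ there.

Let $g$ be $W$ or a component of $f$. Where $P\notin M_0$ we have $(\ps-i\pt)(g\circ P)=dg(\nabla L)$, and the right side is bounded in $L^4$ by \ref{A3}. Subtract from $g\circ P$ a uniformly bounded solution of this equation which is real on $\partial\HH$. The result $v$ is bounded in $L^1$, and is holomorphic in $t+is$ wherever $|v|>R$, for a uniform $R$.

Take first $g=W$. For large $R$, the function $\im v$ is locally constant on the part of the boundary where $\re v>R$. So $(\re v-R)_+$ vanishes near the marked points, and its even reflection is subharmonic. The mean value inequality bounds it. Hence $P(\partial\HH)$ lies in a fixed compact part of the thimbles. Now let $g$ be a component of $f$, and take $R$ larger than the boundary values of $|v|$. Then $(|v|-R)_+$ extends by zero to a subharmonic function, so it is bounded too. As $f$ is proper, this is the $C^0$-estimate. The derivative bounds follow, since exactness excludes sphere and disc bubbles.
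\end{proof}

\subsection{Perturbation and transversality}

\begin{proposition}\label{P.generic}
If $n=\dim_\C M\ge2$, there are compactly supported functions $\phi$, arbitrarily small in $C^\infty$, for which the potential $\psi+\phi$ gives a regular model.
\end{proposition}

\begin{proof}
We take $\phi$ supported in a compact set whose interior contains the set of Proposition \ref{P.C0}, and apply the Sard-Smale theorem. The metric varies by $Q(\cdot,\cdot)+Q(J\cdot,J\cdot)$, where $Q=\Hess\phi$. Suppose that a solution passes exactly once through an embedded arc or disc $S$. Let $\eta$ be a cokernel element which annihilates all variations. Using functions $\phi$ which vanish to second order along $S$, we find at each point of $S$ that
\begin{equation}\label{E.Q}
Q(V,\eta)+Q(JV,J\eta)=0\quad\text{for all symmetric forms $Q$ on }TM/TS.
\end{equation}
Here $V$ is the gradient vector in the equation.

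\Step1 For a soliton, $V=\nabla L_\theta$ spans $TS$. So \eqref{E.Q} makes $\eta$ a multiple of $\nabla H_\theta$. This direction is always present, as $H_\theta$ is conserved. Hence for generic $\phi$ the stable and unstable manifolds meet transversally inside the level set of $H_\theta$, and the solitons are non-degenerate. They are then finite in number. Let $\Gamma$ be their union together with the vacua. From now on, we make only further small changes which vanish to infinite order on $\Gamma$.

\Step2 For generic such changes, the distribution $\C\nabla L$ has no integral surface off $\Gamma$ in the region containing the instantons. Indeed, on such a surface the curvature of the distribution would vanish, together with its first two derivatives along the horizontal lift of $\partial/\partial\re w$. Use holomorphic coordinates $(w=W,y_b)$ with $\psi_{w\bar y_b}=0$ at a given point. Up to an invertible matrix and terms of lower order in $\psi$, these three quantities are $\partial_{\re w}^{\,a}\psi_{w\bar w\bar y_b}$ for $a=0,1,2$. Their vanishing has codimension $6(n-1)>2n$ in the jet space, so Thom's transversality theorem applies.

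\Step3 Let $P$ be a plane instanton other than a soliton. Then $dP$ has rank two somewhere. For a bigon this is because $\int P^*\omega=\int|\partial_\tau P|^2>0$. Otherwise it is because $W\circ P$ covers the interior of the polygon. If the plane $T=dP(\R^2)$ is a complex line, it contains $V=\nabla L$. So by Step 2 there is a disc, embedded by $P$ and mapped off $\Gamma$, on which $T\cap JT=0$.

We claim that it contains a smaller disc whose image is covered only once. The map $P$ is proper over $M\setminus\Gamma$, and the image of the points of rank at most one has zero area. So near a suitable point of the disc, the image is met by finitely many immersed sheets. If the claim failed, Baire's theorem would give a local diffeomorphism $\varphi\neq\mathrm{id}$ with $P\circ\varphi=P$. Since $T\cap JT=0$, the equation $V=\ps P-J\pt P$ determines $\ps P$ and $\pt P$ from $T$. Hence $\varphi$ is a translation. By unique continuation $P$ is periodic, which contradicts its asymptotics.

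\Step4 On the smaller disc, $V$ and $JV$ are independent modulo $T$. So \eqref{E.Q} gives $\eta\equiv bJV$ and $J\eta\equiv-bV$ modulo $T$, for a real function $b$. Then $\eta-bJV\in T\cap JT=0$, that is, $\eta=b\nabla H$. Every map satisfies
\[
\langle\ps P-J\pt P-\nabla L,\nabla H\rangle=\ps(H\circ P)-\pt(L\circ P).
\]
Linearizing at our solution, we get
\begin{equation}\label{E.flux}
\langle D_P\xi,\nabla H\rangle=\ps\big(dH(\xi)\big)-\pt\big(dL(\xi)\big).
\end{equation}
Thus $b\nabla H$ solves the adjoint equation exactly when $b$ is constant. By unique continuation, $\eta=b\nabla H$ on the whole plane. Finally, let $\xi$ change the offset of one leg, of type $kl$. The integral of \eqref{E.flux} is then $\pm\int dL_\theta(\dot p)\,d\sigma=\pm|w_l-w_k|$. Hence $b=0$, and the universal linearization is onto.
\end{proof}

From now on the model is regular.

\section{Compactness}\label{S.compact}

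\subsection{The statement}
Call $I\subset\{1,\dots,m\}$ \emph{saturated} if it contains every $k$ with
\[
w_k\in\widehat I:=\conv\{w_l:l\in I\}+\R_-.
\]
A thimble is \emph{$I$-admissible} if its arc meets the rays $w_l+\R_-$, $l\in I$, at most in its initial point. The thimbles $\Lambda_k$ are admissible for every $I$.

In this section $P_n$ is a sequence of instantons, none of them a soliton, with a fixed fan $\bp$. In the half plane case we also fix the thimbles and the generators $y_a$. We assume that, for some saturated $I$, the thimbles are $I$-admissible and the labels of $\bp$ lie in $I$. We pass to subsequences without comment.

\begin{theorem}[Convergence to webs]\label{T.compact}
There are webs of a fixed decorated type $\w$, with legs $\bp$ and vertices $z_n^\alpha$, which have the following properties.
\begin{enumerate}[label=$(\arabic*)$]
\item The vertices diverge from each other. Each marked point stays at bounded distance from a boundary vertex, and each boundary vertex receives a marked point.
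\item The maps $P_n(z_n^\alpha+\cdot)$ converge to instantons $P^\alpha$, which are not solitons and whose fans are those of the vertices. In the half plane case all labels lie in $I$, and trees of polygons and strips may bubble off at the marked points.
\item On each face, $P_n$ approaches the vacuum exponentially in the distance from the web. Let $\varrho_n$ be the distance to the vertices. Along each edge $|\partial_\tau P_n|\le Ce^{-c\varrho_n}$, and $P_n$ is $Ce^{-c\varrho_n}$-close to the soliton of the edge, with an offset that depends on $\tau$ and stays at bounded distance from the edge.
\end{enumerate}
\end{theorem}

\subsection{Tropical limits}
Let $\Sigma$ be the plane, or $\{s\ge2\}$ in the half plane case. Applying $dW$ to \eqref{E.main} shows that $W\circ P_n$ is a closed vector field on $\Sigma$. More precisely, there are functions $u_n$ with
\[
\nabla u_n=W\circ P_n,\qquad\Delta u_n=|\nabla L|^2\circ P_n .
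\]
Also $|dP_n|^2=|\nabla L|^2+2\omega(\pt P_n,\ps P_n)$. By Stokes' theorem and Proposition \ref{P.C0}, every disc $B_\ell$ of radius $\ell\geq1$ satisfies
\begin{equation}\label{E.linear}
\int_{B_\ell\cap\Sigma}|\nabla L|^2+|dP_n|^2+|\nabla^2u_n|\le C\ell .
\end{equation}

\begin{lemma}\label{L.trop}
Let $y_n$ be any points and $\ell_n\to\infty$. Up to additive constants, the functions $U_n(y)=\ell_n^{-1}u_n(y_n+\ell_ny)$ converge on a plane or a half plane to a tropical function $U$. In the interior of its face $k$, the maps $P_n(y_n+\ell_ny)$ converge locally uniformly to $x_k$.
\end{lemma}

We call $U$ a \emph{tropical limit} at $y_n$ of scale $\ell_n$.

\begin{proof}
By \eqref{E.linear}, $\nabla U_n$ is locally bounded in $BV$, and the rescaled $|\nabla L|^2$ tends to zero in $L^1_{loc}$. So $\nabla U$ is a $BV$ function taking values in $\{w_k\}$. Its derivative is therefore concentrated on the jump set, with density of the form $(w_l-w_k)\otimes\nu$ \cite{AFP}. This matrix is symmetric, has rank one, and has non-negative trace. Hence $U$ is convex. A convex function with these gradients is tropical.

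Inside a face, the measures $\Delta U_n\ge0$ tend to zero. So around any point of the face there are circles, of radius comparable to $\ell_n$, on which $\oint|\nabla L|^2\to0$. By the derivative bounds, $P_n$ converges uniformly on these circles to a vacuum $x$. Near $x$ we have $|W-W(x)|\le C|\nabla L|^2$. On the enclosed discs, therefore,
\[
\int|\nabla L|^2=\oint(W-W(x))\cdot\nu\le C\oint|\nabla L|^2\longrightarrow0 .
\]
So $P_n\to x$ uniformly on these discs, and necessarily $x=x_k$.
\end{proof}

Say that $y_n$ is \emph{deep in the vacuum $k$} if $P_n\to x_k$ uniformly on discs in $\Sigma$ which are centered at $y_n$ and have radii tending to infinity.

\begin{lemma}[Monotonicity]\label{L.mono}
Suppose that $y_n,y_n'$ are deep in the vacua $k,k'$, and that the unit vectors $v_n$ along $y_n'-y_n$ converge to $v$. Then $(w_{k'}-w_k)\cdot v\ge0$.
\end{lemma}

\begin{proof}
If not, choose $b$ strictly between $w_{k'}\cdot v$ and $w_k\cdot v$, and different from every $w_l\cdot v$. Let $\chi\geq0$ be a mollifier which is positive exactly on the open unit disc. Let $\tilde u_n$ be the mollification of $u_n$ at a scale $\ell_n\to\infty$ smaller than the radii of the two discs. Along $[y_n,y_n']$, the function $\partial_{v_n}\tilde u_n$ passes from above $b$ to below $b$. So at some point it equals $b$ and has non-positive derivative. The tropical limit at that point satisfies
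\[
\int\chi\,\partial_vU=b,\qquad\int\chi\,\partial_v^2U\le0 .
\]
As $U$ is convex, all its walls in the unit disc are parallel to $v$. So $\partial_vU$ is constant there, equal to some $w_l\cdot v$. This is a contradiction.
\end{proof}

In the half plane case it follows that \emph{every label $k$ of a tropical limit lies in $I$}. Indeed, let $v$ point into $\HH$ and not be parallel to a leg. Taking $y_n'$ far out on $y_n+\R_+v$ gives $w_k\cdot v\le\max_{l\in I}w_l\cdot v$. Such $v$ are dense among the directions of $\HH$, so $w_k\in\widehat I$.

\begin{lemma}[Junctions]\label{L.junction}
There are finite sets $Z_n$ of bounded cardinality with the following properties. They contain the marked points. Every interior vertex of every tropical limit is a limit of rescaled points of $Z_n$. Each unmarked point of $Z_n$ is a vertex of some tropical limit centered at it.
\end{lemma}

\begin{proof}
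Choose a finite set of points $a\in\C$ which avoids all segments $[w_k,w_l]$ and meets the interior of every triangle of critical values. Call $z_n$ an \emph{$a$-junction} if it minimizes $u_n-a\cdot z$ on discs in $\Sigma$ centered at $z_n$, with radii tending to infinity.

At any scale below these radii, a tropical limit at an $a$-junction has $a$ in its subdifferential at the origin. So the origin is a vertex, with $a$ in the interior of its polygon. Hence, for every $v\neq0$, there are points near $z_n$ which are deep in a vacuum $k$ with $(w_k-a)\cdot v>0$. Suppose that two $a$-junctions diverged from each other in the direction $v$. Applying this observation to $v$ at the first and to $-v$ at the second would contradict Lemma \ref{L.mono}. So any two $a$-junctions stay at bounded distance.

Go through the points $a$ in turn. Whenever a subsequence has an $a$-junction, pass to it and put that junction in $Z_n$. Now let $y$ be an interior vertex of a tropical limit $U$, and take $a$ inside its polygon. Then $U-a\cdot z$ has a strict minimum at $y$. So there is an $a$-junction which converges to $y$ after rescaling.
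\end{proof}

\subsection{Slices}
For a path $\gamma$ from $x_k$ to $x_l$, with $\theta=\arg(w_l-w_k)$, put
\[
\CS(\gamma)=-\int\gamma^*\lambda-\int\big(H_\theta(\gamma)-H_\theta(x_k)\big)d\sigma,\qquad E(\gamma)=\|\dot\gamma-\nabla L_\theta\|_{L^2}^2 .
\]
Then \eqref{E.rot} is the downward gradient flow of $\CS$, and $E$ is the squared norm of the gradient. We also consider paths on $[0,\infty)$ from an $I$-admissible thimble $\Lambda$ to $x_k$, with $k\in I$. For these we take $\theta=0$ and subtract $h(\gamma(0))$ from $\CS$. All paths lie in the compact set of Proposition \ref{P.C0}.

\begin{lemma}\label{L.PS}
There is $\epsilon_1>0$ such that every path with $E(\gamma)<\epsilon_1$ satisfies
\[
\|\gamma-p\|_{L^2_1}^2+|\CS(\gamma)-\CS(p)|\le CE(\gamma).
\]
In the first case $p$ is a translate of a $kl$-soliton. In the second case $\Lambda$ starts at $x_k$, and $p$ is the constant path.
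\end{lemma}

\begin{proof}
The quantity $\|\dot\gamma\|^2+\|\nabla L\|^2=E+2\int\gamma^*dL_\theta$ is bounded. So a sequence with $E\to0$ converges to a broken flow line, along which $H_\theta$ is constant. By general position it is unbroken. In the second case it projects into $w_k+\R_-$, so admissibility forces it to be constant. Hyperbolicity of the vacua upgrades the convergence to $L^2_1$. The inequality then expresses the non-degeneracy of $\CS$ transverse to its critical set.
\end{proof}

Consider a rectangle with sides comparable to $\ell$, in which $P_n$ is close to $x_k$ and $x_l$ on the two sides of a thin strip in the $\tau$-direction. By \eqref{E.decay} we can cut $P_n$ off to these vacua, away from the strip, with error $O(e^{-c\ell})$. Each line $\tau=\text{const}$ then gives a path, which we call a \emph{slice}. Its values $\CS(\tau)$ and $E(\tau)$ satisfy
\begin{equation}\label{E.slice}
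\CS'(\tau)=-E(\tau)+O(e^{-c\ell}),\qquad\int|\partial_\tau P_n|^2d\sigma=E(\tau)+O(e^{-c\ell}).
\end{equation}
The same applies to a rectangle along $\partial\HH$, away from the marked points, in which $P_n$ is close to $x_k$ outside a thin neighborhood of the boundary. A slice is \emph{good} if $E<\epsilon_1$.

Suppose that $\ell\to\infty$, that the thin strip has width $o(\ell)$, and that $P_n$ converges to the vacua outside it. Then \eqref{E.linear} and the Cauchy-Schwarz inequality give $\int|\CS|\,d\tau=o(\ell^2)$. Integrate \eqref{E.slice} against a cutoff function of scale $\ell$. We find that
\begin{equation}\label{E.mean}
\text{the mean of $E$ over any fixed interior portion of the rectangle tends to zero.}
\end{equation}

\begin{lemma}[The boundary]\label{L.boundary}
In a tropical limit, take an open boundary interval which contains no limit of marked points, and let $\Lambda$ be its thimble. Then no wall meets this interval. The adjacent face is labeled by the initial vacuum $x_k$ of $\Lambda$, and $P_n\to x_k$ locally uniformly up to the boundary.
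\end{lemma}

\begin{proof}
Take a point of the interval which is not on a wall, and let $k\in I$ be the label of its face. By \eqref{E.mean} there are slices with $E\to0$ on both sides of the point. By Lemma \ref{L.PS}, $\Lambda$ starts at $x_k$, and the actions of these slices have the same limit. By \eqref{E.slice}, $\int E\,d\tau\to0$ between them. Elliptic estimates for the linear equation satisfied by $\pt P_n$ show that $E\to0$ for all slices in between, away from the two ends. So $P_n\to x_k$ there.

Thus all faces adjacent to the interval have the same label. No wall is parallel to $\partial\HH$, and the labels increase strictly across walls that end on $\partial\HH$. So no wall meets the interval.
\end{proof}

\subsection{Proof of Theorem \ref{T.compact}}
Let $\varrho_n$ be the distance to $Z_n$. Suppose first that $Z_n$ is empty. Then we are on the plane and $\bp$ is a bigon, since otherwise some $u_n-a\cdot z$ would have a global minimum. In that case the lines $\tau=\text{const}$ are slices without any cutoff, and we go directly to Step 3. Not all slices are good there, because $P_n$ is not a soliton.

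\Step1 Suppose that $\varrho_n(y_n)\to\infty$, and take a tropical limit at $y_n$ of this scale. By Lemmas \ref{L.junction} and \ref{L.boundary}, its walls have no end points in the open unit disc. Two walls of one face are never parallel, as no three critical values are collinear. No wall is parallel to $\partial\HH$. So there is a universal $c_0>0$ such that the disc of radius $2c_0$ meets at most one wall, and misses $\partial\HH$ if it does meet one.

Arguing by contradiction, we obtain the following. For each $\eta>0$ there is $R$ such that, for large $n$ and $\varrho_n(y)\ge R$, one of two things happens on the disc $B(y,c_0\varrho_n(y))$:
\begin{itemize}
\item $P_n$ is $\eta$-close to a single vacuum; or
\item the disc misses $\partial\HH$, and $P_n$ is $\eta$-close to $x_k$ and $x_l$ on the two sides of a strip of width $\eta\varrho_n(y)$ orthogonal to $w_l-w_k$.
\end{itemize}

\Step2 Fix $\eta$ small. Take a point with $\varrho_n\ge R$ at which $P_n$ is not $\eta$-close to a vacuum. It lies in such a strip. Every transversal of the strip contains another point of this kind, so we can move along the strip and repeat. This produces a \emph{chain} of overlapping rectangles with a constant pair $(k,l)$. The chain follows a graph of small slope over the $\tau$-axis, and in each direction it either reaches $\{\varrho_n<R\}$ or goes to infinity. Outside the chains and $\{\varrho_n<R\}$, the map $P_n$ is close to the vacua.

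\Step3 Along a chain, slices are defined with errors $O(e^{-c\varrho_n})$. These errors have bounded integral in $\tau$, because $Z_n$ has bounded cardinality. If $R$ is large, then by \eqref{E.mean} every rectangle contains a good slice. The action of a good slice is bounded, so \eqref{E.slice} bounds $\int E\,d\tau$ uniformly between any two good slices. Elliptic estimates for $\partial_\tau P_n$ give
\begin{equation}\label{E.elliptic}
E(\tau)\le C\int_{\tau-1}^{\tau+1}E+Ce^{-c\varrho_n}.
\end{equation}
Hence the slices which are not good fall into boundedly many runs of bounded length.

The two good slices flanking a run are at bounded $L^2$-distance. So their solitons have offsets at bounded distance. Outside a bounded neighborhood of these offsets, $P_n$ is close to the vacua on the run. To see this, take points on the run further and further away. By the bound on $\int E$ and the form of the flanking slices, tropical limits of slowly growing scale at these points are affine, and Lemma \ref{L.trop} applies. For each run that diverges from $Z_n$, add to $Z_n$ a point of this bounded neighborhood. The limit of $P_n$ at such a point depends on $\tau$. From now on $\varrho_n$ refers to the enlarged set.

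On the stretches which remain, all slices are good, and so they are close to translates of one soliton $p$. Fix a slice $\tau$ and put $G(T)=\int_{\tau-T}^{\tau+T}E$. For $T\le c\varrho_n$, Lemma \ref{L.PS} and \eqref{E.slice} give
\[
G(T)\le CG'(T)+Ce^{-c\varrho_n}.
\]
Since $G$ is bounded, it follows that $G(1)\le Ce^{-c\varrho_n}$. By \eqref{E.elliptic} and Lemma \ref{L.PS}, both $\partial_\tau P_n$ and the distance of the slice to a translate of $p$ are $O(e^{-c\varrho_n})$. Integrating, the offset has bounded variation along the stretch.

\Step4 Each chain is now within bounded distance of a straight line. The number of chains is bounded, since each one ends near $Z_n$ or follows a leg of $\bp$. Merge the points of $Z_n$ which stay at bounded distance, and cut each chain at the points from which it stays at bounded distance. We obtain a plane graph of fixed type, whose edges carry solitons and whose faces carry vacua. By Step 1, edges without a common vertex diverge from each other. By Step 3, the positions of the vertices satisfy $A\bz_n=O(1)$, so a bounded correction gives $A\bz_n=0$.

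The corrected graph is embedded. The labels of its faces are the gradients of a continuous piecewise linear function, which is convex across each edge. So it is a web. Property (3) follows from Step 3 and \eqref{E.decay}.

At each vertex a limit exists by Proposition \ref{P.C0}, together with Gromov-Floer compactness near the marked points. Property (3) passes to the limit, so $P^\alpha$ is an instanton with the fan of $\alpha$. It is not a soliton, by the choice of $Z_n$. \qed

\section{The Gluing Theorem}\label{S.glue}

\subsection{The index formula}
Let $\iota_\alpha=2$ for an interior vertex and $\iota_\alpha=1$ for a boundary vertex.

\begin{lemma}\label{L.index}
In the situation of Theorem \ref{T.compact}, for large $n$,
\[
\ind P_n=\dim\w+\sum_\alpha(\ind P^\alpha-\iota_\alpha)+\sum_{\text{bubbles }b}(\dim b+1).
\]
Here $\dim b\ge0$ is the dimension of the moduli space of the polygon or strip $b$.
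\end{lemma}

\begin{proof}
The contribution of the bubbles is the usual one, so assume that there are none. Choose a unit vector $v$ which is not orthogonal to any wall. Replace the weight $e^{\delta|z|}$ by $e^{\delta v\cdot z}$, and omit the offsets. By Lemma \ref{L.model}, this lowers the index by the number of legs whose direction has positive product with $v$. Away from the vertices, the new operators are locally close to invertible model operators. By excision, their index is additive over the vertices. Each internal edge is a leg with positive product for exactly one of its two vertices. Hence
\begin{equation}\label{E.add}
\ind P_n=\sum_\alpha\ind P^\alpha-\#\{\text{internal edges}\}.
\end{equation}
Since $A$ is onto, $\dim\w=\sum\iota_\alpha-\#\{\text{internal edges}\}$.
\end{proof}

\subsection{Ends of moduli spaces}

\begin{theorem}\label{T.glue}
Fix asymptotic and boundary conditions as in Section \ref{S.compact}. Modulo translation, the rigid instantons form a finite set. Those of index one higher form a one-manifold, whose ends correspond bijectively to the following configurations:
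\begin{enumerate}[label=$(\roman*)$]
\item a decorated taut type with legs $\bp$, with a rigid instanton at each vertex, the marked points being distributed in order among the boundary vertices;
\item in the half plane case, a rigid instanton with one rigid polygon or strip attached at a marked point.
\end{enumerate}
\end{theorem}

\begin{proof}
All terms in Lemma \ref{L.index} are non-negative. If $\w$ has one vertex and there is no bubble, then Theorem \ref{T.compact}(3) gives convergence in the moduli space. This proves finiteness. It also shows that a divergent sequence in the one-manifold converges to a configuration $(i)$ or $(ii)$. Case $(ii)$ is glued along a strip-like end as in \cite{S08}. We treat $(i)$.

\Step1 Fix representatives $P^\alpha$ and translate them by $z^\alpha$. The offsets match along all internal edges exactly when $A\bz=b$, for a fixed vector $b$. Now $A$ is onto and $\w$ is taut. So up to translation the solutions are
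\[
\bz(\ell)=\bz^0+\ell\bz^1,
\]
where $\bz^1$ is a web of type $\w$. Let $\varrho$ be the distance to the vertices. For large $\ell$ define $P_\ell$ by patching together the translated $P^\alpha$ on discs of radius $c\ell$, the solitons near the remaining parts of the edges, and the vacua elsewhere. It solves the equation up to $O(e^{-c\max(\varrho,\ell)})$. There is a further error $o(1)$ near the marked points, coming from the convergence of the perturbation data.

\Step2 Choose a function $\varphi$ comparable to $\varrho$, with Lipschitz constant independent of $\ell$, which near each edge is the distance to the nearer end point. For $\mathbf a=(a_e)$, let $P_{\ell,\mathbf a}$ be obtained by shifting $P_\ell$ sideways by $a_e$ along every edge $e$, internal or not. The shift is cut off outside a conical neighborhood of the edge and near its end points. We look for solutions
\[
\exp_{P_{\ell,\mathbf a}}(\xi),\qquad\xi\in e^{-\delta\varphi}L^4_1 ,
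\]
allowing also small displacements $\mathbf t$ of the marked points. At the midpoint of each internal edge we require that $\xi$ be orthogonal to $\dot p$ on the unit disc. This removes the redundancy between $a_e$ and $\xi$.

Where the shifts are cut off, $|dP_\ell|\le Ce^{-c\varrho}$. So the equation is a map of $(\mathbf t,\mathbf a,\xi)$ to $e^{-\delta\varphi}L^4$ whose first and second derivatives are bounded independently of $\ell$. Its value at the origin tends to zero. By \eqref{E.add}, its linearization has index $\dim\w$.

For a map close to a translate of $P^\alpha$ we define a translation equivariant position $\zeta^\alpha$. At an interior vertex we use a local slice for the translation action, defined on a fixed disc. At a boundary vertex we use the first marked point. These are normalized to vanish at $P^\alpha$. Fix a linear projection $\Pi$ onto $\ker A$, and add the equation
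\begin{equation}\label{E.normal}
\Pi\big(\boldsymbol\zeta-\bz(\ell)\big)=0 .
\end{equation}
The linearization $\mathbf D_\ell$ of the combined system has index zero.

\Step3 We claim that $\mathbf D_\ell$ has uniformly bounded inverse. Patch the estimates of Lemma \ref{L.model} by a slowly varying partition of unity. This bounds $\|\xi\|$ in terms of $\|\mathbf D_\ell(\mathbf t,\mathbf a,\xi)\|$, $|\mathbf t|$, $|\mathbf a|$, and the weighted $L^4$-norm of $\xi$ on fixed neighborhoods of the vertices and the midpoints. Suppose now that there are unit vectors, with $\ell\to\infty$, whose images tend to zero.

Near a vertex they converge to an element of $\ker D_{P^\alpha}$. By rigidity this is an infinitesimal translation $\dot z^\alpha$. The offsets it induces on the adjacent edges are the limits of the $a_e$. Hence $A\dot\bz=0$, and then \eqref{E.normal} gives $\dot\bz=0$. So $\mathbf t$, $\mathbf a$ and the local norms at the vertices tend to zero.

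Near a midpoint, multiply $\xi$ by the value of $e^{\delta\varphi}$ at that point. The limit lies in the kernel of the soliton operator on $e^{\delta|\tau|}L^4_1$. So it is a multiple of $\dot p$, and it vanishes by the orthogonality condition. All terms in the bound for $\|\xi\|$ thus tend to zero, which is a contradiction.

By the implicit function theorem, for each large $\ell$ there is exactly one solution in a ball of fixed radius. These solutions depend smoothly on $\ell$ and converge to the given configuration. By \eqref{E.normal}, no two of them are translates of each other.

\Step4 Conversely, let $P_n$ converge to the configuration. By Theorem \ref{T.compact}(3), the offset of $P_n$ along an internal edge varies by $o(1)$ outside large discs about its end points. Hence $A\boldsymbol\zeta(P_n)\to b$. After a translation, \eqref{E.normal} holds for some $\ell_n\to\infty$, and then $\boldsymbol\zeta(P_n)-\bz(\ell_n)\to0$.

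Choose $a_e$ so that the orthogonality condition holds on internal edges, and so that it matches the asymptotic offset on legs. Integrate the bound on $\partial_\tau P_n$ from the midpoint, or from infinity, and use the decay on the faces. This gives $|\xi|\le Ce^{-c\varphi}$, and likewise for its derivative. Moreover $\mathbf t\to0$, $\mathbf a\to0$, and $\xi\to0$ near the vertices. Since $\delta<c$, the solution $P_n$ eventually lies in the ball of uniqueness. So the configuration is the limit of exactly one end.
\end{proof}

\subsection{The functor}
Let $\beta(\bp)\in\F$ be the number of rigid plane instantons with fan $\bp$, modulo translation. A one-manifold has an even number of ends, so Theorem \ref{T.glue} gives \eqref{E.MC}. With Lemma \ref{L.Ainfty}, this proves part (1) of Theorem \ref{T.main}.

Let $I$ be saturated. The fans with a label outside $I$ span an ideal of $\sV$, because the region of the output of \eqref{E.mu} contains all labels of the inputs. Let $\sV_I$ be the quotient, with morphism spaces $\hR^I_{ij}$. The objects outside $I$ are zero in $\sV_I$.

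Let $\sO$ be the category of an ordered collection of $I$-admissible thimbles. Send each thimble to its initial vacuum, and put
\[
F_I^d(y_d,\dots,y_1)=\sum_{\bp}\#\{\text{rigid half plane instantons}\}/\R\;\cdot\;\bp ,
\]
where $\bp$ runs over fans with labels in $I$.

\begin{proposition}\label{P.functor}
The maps $F_I^d$ form an $A_\infty$-functor $F_I:\sO\to\sV_I$.
\end{proposition}

\begin{proof}
In Theorem \ref{T.glue}, the ends $(i)$ count the terms $\mu^q(F_I^{d_q}(\cdots),\dots,F_I^{d_1}(\cdots))$. The ends $(ii)$ count the terms $F_I(\dots,\mu_\sO(\cdots),\dots)$.
\end{proof}

For $\sO=\sA$ and $I=\{1,\dots,m\}$ this is the functor $F$. For $\sO=\sA$ and general $I$, the functor $F_I$ is $F$ followed by the projection $\sV\to\sV_I$.

\subsection{Gradings}\label{S.grading}
Suppose that $2c_1(TM)=0$. Fix a quadratic volume form and gradings of the $\Lambda_k$. Given a fan $\bp$ on a path from $i$ to $j$, take a Hermitian bundle with a quadratic volume form over $\HH$, which near infinity is pulled back by a model map. Take a graded Lagrangian boundary condition running from $T_{x_i}\Lambda_i$ to $T_{x_j}\Lambda_j$. These data are unique up to homotopy. Define $\deg\bp$ as the index of the resulting operator, with offsets and without marked points.

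The degree of a Floer generator is the index of a similar half plane operator \cite[Section 11]{S08}. Gluing those operators to $D_P$ gives
\[
\ind P=d+\deg\bp-\sum\deg y_a ,
\]
so $F^d$ has degree $1-d$. Next apply the excision formula \eqref{E.add} to a taut web, with rigid instantons at the interior vertices and the operators just defined at its $d$ boundary vertices. It shows that $\mu^d$ has degree $2-d$.

\part{The Comparison}

\section{Proof of Theorem \ref{T.main}}\label{S.proof}

\subsection{Quotients}
Let $\sO$ and $I$ be as in Proposition \ref{P.functor}. For thimbles $X\prec X'$ starting in $I$, put
\[
Q_I(X,X')=\bigoplus\hom(X_q,X')\otimes\hom(X_{q-1},X_q)\otimes\dots\otimes\hom(X,X_1).
\]
The sum is over chains $X\prec X_1\prec\dots\prec X_q\prec X'$, $q\ge0$, in which every $X_a$ starts outside $I$. With the bar differential, these are the morphism complexes of the directed quotient of $\sO$ by the thimbles outside $I$; compare \cite{LO}. The functor $F_I$ sends those thimbles to zero. So it descends to an $A_\infty$-functor $\Phi_I$ from the quotient to $\sV_I$, which applies $F_I$ to the concatenation of its arguments.

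\begin{proposition}\label{P.quotient}
For every saturated $I$ and all $i<j$ in $I$, the chain map
\[
\Phi_I^1:Q_I(\Lambda_i,\Lambda_j)\longrightarrow\hR^I_{ij}
\]
is a quasi-isomorphism.
\end{proposition}

The case $I=\{1,\dots,m\}$ is part (2) of Theorem \ref{T.main}. We argue by induction on $j-i$, and for fixed $i,j$ on the size of $I$. Both sides depend only on $I\cap[i,j]$, which is again saturated. So we assume $I\subset[i,j]$.

\subsection{Removing one critical value}
Suppose that some critical value of $I$ lies strictly to the right of the line through $w_i$ and $w_j$. Among those farthest from the line, let $w_l$ be the lowest. It is an extreme point of $\widehat I$, so $I'=I\setminus\{l\}$ is saturated.

\begin{lemma}\label{L.remove}
There is a short exact sequence of complexes
\[
0\to\hR^I_{lj}\otimes\hR^I_{il}\xrightarrow{\ \mu^2\ }\hR^I_{ij}\to\hR^{I'}_{ij}\to0 .
\]
\end{lemma}

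\begin{proof}
The kernel of the projection is spanned by the fans passing through $l$. Since $w_l$ is extreme, the concatenation of convex paths in $I$ from $i$ to $l$ and from $l$ to $j$ is convex. So concatenation identifies the basis of the first term with the basis of this kernel.

Concatenation is the contribution to $\mu^2$ of the web with no interior vertex. Any other taut web with the same two boundary vertices has an interior vertex of valence at least three. Its output therefore has a strictly larger region. That region contains $w_l$, so if the output lies in $I$, it passes through $l$. Thus $\mu^2$ is triangular with respect to inclusion of regions, with ones on the diagonal.
\end{proof}

Sort the words in $Q_{I'}(\Lambda_i,\Lambda_j)$ according to whether they involve $\Lambda_l$. This identifies
\[
Q_{I'}(\Lambda_i,\Lambda_j)=\Cone\big(\mu^2:Q_I(\Lambda_l,\Lambda_j)\otimes Q_I(\Lambda_i,\Lambda_l)\to Q_I(\Lambda_i,\Lambda_j)\big).
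\]
The maps $\Phi_I^1\otimes\Phi_I^1$, $\Phi_I^1$ and $\Phi_I^2$ form a chain map from this cone to the cone of the map $\mu^2$ in Lemma \ref{L.remove}. By that lemma, the latter cone projects quasi-isomorphically onto $\hR^{I'}_{ij}$. The composite is $\Phi_{I'}^1$, which is a quasi-isomorphism by induction. So is $\Phi^1_I\otimes\Phi^1_I$, by induction on $j-i$. The five lemma now gives Proposition \ref{P.quotient} for $(I,i,j)$.

\subsection{A single segment}
It remains to treat the case where $I$ consists of $i$, $j$ and the intermediate critical values to the left of $[w_i,w_j]$. Then $\hR^I_{ij}=R_{ij}$. Let $\theta=\arg(w_j-w_i)\in(0,\pi)$, and subtract a constant from $W$ so that the midpoint of the segment is $0$. The segment then lies in $\{H_\theta=0\}$, and its right side is $\{H_\theta<0\}$. We introduce two new arcs, both contained in $\{H_\theta\le0\}$.

The arc $\gamma_i'$ follows the segment from $w_i$ until just past the midpoint. It then continues slightly to the right of the line, until it is just higher than $w_j$, and there it turns horizontally to the right.

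The arc $\gamma_j'$ follows the segment from $w_j$ until just past the midpoint. It then makes a small turn into $\{H_\theta<0\}$ and comes back up, close to $\gamma_i'$ and on its right. Finally it runs alongside $\gamma_j$ and ends below it.

The two arcs meet only in a short interval about the midpoint. Their thimbles $\Lambda_i'$ and $\Lambda_j'$ are $I$-admissible, and
\[
(\Lambda_i',\Lambda_i,\Lambda_{i+1},\dots,\Lambda_j,\Lambda_j')
\]
is an ordered collection. We extend the given data to this collection. For the pairs $(\Lambda_i',\Lambda_i)$, $(\Lambda_j,\Lambda_j')$ and $(\Lambda_i',\Lambda_j')$ we make special choices, described next.

The thimbles $\Lambda_i',\Lambda_i$ meet transversally in the single point $x_i$, and $\Lambda_j,\Lambda_j'$ in the single point $x_j$. For these two pairs we use no perturbation. Denote the generators by $e_i$ and $e_j$.

\begin{lemma}[Units]\label{L.unit}
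We have $F_I^1(e_i)=1\in\hR_{ii}$ and $F_I^1(e_j)=1\in\hR_{jj}$.
\end{lemma}

\begin{proof}
For a solution with the empty fan, Stokes' theorem gives $\int|\pt P|^2=\int P^*\omega=0$. So the only solution is the constant one. The same identity shows that its linearization, with the marked point fixed, is injective.

For both pairs, the initial directions of the two arcs satisfy $\pi>\theta_0>\theta_1>-\pi$. The boundary conditions are $e^{J\theta_0/2}E_+$ for $t<0$ and $e^{J\theta_1/2}E_+$ for $t>0$. So the leading local solutions at the marked point are multiples of $(t+is)^\nu$, with $\nu=(\theta_0-\theta_1)/2\pi$. As $\theta_0$ decreases to $\theta_1$, the exponent $\nu$ decreases to zero. Hence the index is that of the problem with one boundary condition and no marked point. This index is zero by Lemma \ref{L.model}, so the constant solution is regular and rigid.
\end{proof}

\begin{lemma}[Solitons]\label{L.segment}
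For suitable regular data, $F_I^1:\hom(\Lambda_i',\Lambda_j')\to R_{ij}$ is an isomorphism of complexes.
\end{lemma}

\begin{proof}
\Step1 \emph{The generators.} As Floer Hamiltonian we take $K_0=-\frac\epsilon2\chi L_\theta^2$. Here $\epsilon$ is small, and $\chi\ge0$ is a cutoff function equal to $1$ near $\Lambda_i'\cap\Lambda_j'$. All chords lie near this intersection, where $X_{K_0}=-\epsilon L_\theta\nabla H_\theta$. This flow preserves $L_\theta$.

Where $L_\theta>0$, the flow decreases $H_\theta$. A chord there would start in $\{H_\theta\le0\}$ and end on $\Lambda_j'$, where $H_\theta=0$, which is impossible. Where $L_\theta<0$, the flow increases $H_\theta$. A chord there would start at $H_\theta=0$ and end in $\{H_\theta\le0\}$, which is also impossible. So the chords are the constant ones at the points $q(0)$, where $q$ is an $ij$-soliton. At such a point
\[
T\Lambda_i'\cap T\Lambda_j'=\R\dot q(0),
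\]
and both tangent spaces lie in $\ker dH_\theta$. The linearized flow $\xi\mapsto\xi-\epsilon\,dL_\theta(\xi)\nabla H_\theta$ makes them transverse. Thus the chords are non-degenerate.

\Step2 \emph{The energy identity.} Put the marked point at the origin, and write $t+is=\rho e^{i\vartheta}$. Let $\nu=-\chi_1(\rho)\,d\vartheta/\pi$, where $\chi_1$ decreases from $1$ to $0$ in a small neighborhood of $\rho=0$. Then $d\nu\ge0$. Let $\phi^\sigma$ be the flow of $\nabla L_\theta$, and define
\[
\kappa=-H_\theta\,d\sigma+K_z\,\nu,\qquad K_z=K_0\circ\phi^{-\sigma(z)}\le0 .
\]
We use the equation $(dP-X_\kappa)^{0,1}=0$, with any family $J_z$ as in Section \ref{S.moduli}. It has the form \eqref{E.half}, with $Y$ a cutoff of $\nabla L_\theta\otimes d\sigma-\nabla L\otimes ds$. Indeed, this difference has no $(0,1)$-part where $J_z=J$. Conjugating by the flow was chosen so that the curvature of $\kappa$ is exactly $K_z\,d\nu$.

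Put $a(p)=\int p^*\lambda$. For a solution with input $q(0)$ and fan $p$, Stokes' theorem gives $\int P^*\omega=a(q)-a(p)$. The energy identity is therefore
\begin{equation}\label{E.energy}
\frac12\int|dP-X_\kappa|^2=a(q)-a(p)+\sin\theta\int_{\partial\HH}H_\theta(P)\,dt+\int K_z(P)\,d\nu .
\end{equation}
The last two terms are non-positive. So $a(p)\le a(q)$, and equality forces $dP=X_\kappa$. In that case $P=q(\sigma)$ and $p=q$. Conversely $P=q(\sigma)$ is a solution for every $J_z$. It satisfies the boundary conditions because the two arcs cover the two halves of the segment, and $K_z$ vanishes to second order along it.

\Step3 \emph{Regularity of $P=q(\sigma)$.} We keep the marked point fixed and show that $D_P$ is invertible. Let $\nabla$ be the connection on $P^*TM$ obtained by linearizing $dP-X_\kappa$. For $\xi\in\ker D_P$, the linearized energy identity is
\[
\int|\nabla\xi|^2=\int\Hess K_z(\xi,\xi)\,d\nu\le0 .
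\]
So $\xi$ is parallel, and it vanishes because the chord is non-degenerate. It remains to show that the index is at least zero.

Set $\epsilon=0$, and allow slow exponential growth on the strip-like end. We claim that the resulting operator $\nabla^{0,1}$ is onto, with kernel $\R\dot q$. The connection is now flat, and both boundary conditions are parallel. To $\xi$ in the kernel associate the $1$-form $\alpha=\nabla\xi$. To $\eta$ in the cokernel associate $\alpha=J\eta\,d\sigma-\eta\,d\tau$. In either case $\alpha$ is closed, square integrable, and complex linear or antilinear. Its tangential boundary values satisfy the boundary conditions. It also decays exponentially at infinity; for $\eta$ this is because $\eta$ annihilates the change of offset.

Write $\alpha=\nabla\zeta$ with $\zeta$ satisfying the boundary conditions. Then $\|\alpha\|_{L^2}^2$ is, up to sign, the limit of $\int\omega(\zeta,\alpha)$ over arcs which cross $\HH$ and recede to infinity. Choose these arcs monotone in $\sigma$. The linearized flow along $q$ has an exponential dichotomy modulo $\dot q$. So on each arc, $\zeta$ differs from a multiple of $\dot q$ by an exponentially small amount. Moreover $\int\omega(\dot q,\nabla\zeta)=0$ over the arc, since $\dot q$ satisfies both boundary conditions. Hence $\alpha=0$, which proves the claim.

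The weighted operator thus has index one, and this persists for small $\epsilon>0$. Removing the weight crosses at most one eigenvalue of the asymptotic operator. So $D_P$ has index $0$ or $1$. Being injective, it is invertible.

\Step4 \emph{Conclusion.} For any other solution, $dP\ne X_\kappa$ at points arbitrarily close to the marked point. Otherwise it would agree with $q(\sigma)$ there, and hence everywhere by unique continuation. So a generic choice of $J_z$ makes all other solutions regular. Then
\[
F_I^1(q(0))=q+\text{a sum of solitons $p$ with }a(p)<a(q),
\]
and this map is invertible.
\end{proof}

\subsection{End of the proof}
Let $N$ be the set of indices between $i$ and $j$ which are not in $I$. Their critical values are those to the right of the segment. The arcs $\gamma_l$, $l\in N$, are disjoint from $\gamma_i'$. Using the zero Hamiltonian for these pairs, we have
\[
Q_I(\Lambda_i',\Lambda_j')=\hom(\Lambda_i',\Lambda_j').
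\]
So by Lemma \ref{L.segment}, $\Phi_I^1$ is an isomorphism on this complex.

By Theorem \ref{T.Seidel}, the $\Lambda_l$ with $l\in N$ form an exceptional collection in $\sF$. Let $\EuScript N$ be the triangulated subcategory they generate. Suppose that $X$ precedes all of them and $X'$ follows all of them. Then $Q_I(X,X')$ is the complex of morphisms from $X$ to the iterated mutation of $X'$ through this collection. It therefore computes $\Hom_{\sF/\EuScript N}(X,X')$.

Replace the $\gamma_k$ by the horizontal rays isotopic to them. The region between $\gamma_i$ and $\gamma_i'$ then contains exactly the critical values $w_l$, $l\in N$, together with their rays. Complete these rays and $\gamma_i$ to a system of $m$ disjoint arcs, by arcs outside the region. In this system $\gamma_i'$ is obtained from $\gamma_i$ by successive Hurwitz moves across the $\gamma_l$. By Theorem \ref{T.Seidel} there is a morphism $\Lambda_i'\to\Lambda_i$ whose cone lies in $\EuScript N$. It is non-zero, because $\Lambda_i\notin\EuScript N$. As $\HF(\Lambda_i',\Lambda_i)=\F e_i$, it equals $e_i$. Similarly, $\gamma_j'$ is isotopic to $\gamma_j$, so $e_j$ is an isomorphism in $\sF$.

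Composition with $e_i$ and $e_j$ is therefore an isomorphism
\[
H\big(Q_I(\Lambda_i,\Lambda_j)\big)\longrightarrow H\big(Q_I(\Lambda_i',\Lambda_j')\big).
\]
Since $\Phi_I$ is a functor, Lemma \ref{L.unit} shows that this isomorphism commutes with the two maps to $H(R_{ij})$. The map from its target is an isomorphism, hence so is the map from its source. This proves Proposition \ref{P.quotient}. Together with Proposition \ref{P.generic} and Section \ref{S.grading}, it completes the proof of Theorem \ref{T.main}. \qed

\begin{proof}[Proof of Corollary \ref{C.triangle}]
The path $1,2,3$ is not convex, so $\hR_{ij}=R_{ij}$ for all $i<j$. The only taut type contributing to $\mu^2:R_{23}\otimes R_{12}\to R_{13}$ has two edges leaving the boundary and meeting in one trivalent vertex. Hence the matrix coefficients of $\mu^2$ are the counts of rigid instantons for the triangle. By Theorem \ref{T.main}, $\mu^2$ induces the product of $H(\sA)$.
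\end{proof}

\end{document}
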